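\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage{algorithm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\prob}{\mathbf{Pr}}
\newcommand{\expe}{\mathbf{E}}
\newcommand{\ceil}[1]{\left\lceil #1 \right\rceil}
\newcommand{\floor}[1]{\left\lfloor #1 \right\rfloor}

\begin{document}
\begin{center}
{\Large\bf A Power Saving in the Average Complexity\\[1mm] of Comparison-Based Sorting}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study how closely the number of comparisons used in sorting can approach the
information-theoretic bound $\lg n!$. Iwama and Teruyama came within $0.033n$ of it on
average, and Sergeev later came within $o(n)$, even in the worst case. We show that
$\lg n!+O(n^{3/4}\log n)$ comparisons suffice on average. The algorithm confines each new
element to an interval of a growing sorted sequence and postpones its insertion until that
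interval has about a power of two of gaps. Comparisons between new elements are used to
spread these ``deadlines'' uniformly over time. A simpler algorithm built on the same
two-element operation uses $\lg n!+O(n\log\log n/\log n)$ comparisons in the worst case,
which also improves the previous bound.
\end{abstract}

\section{Introduction}

A comparison-based algorithm that sorts $n$ elements is a binary decision tree with a leaf
for each of the $n!$ orders. Let $S(n)$ be the least height of such a tree and $\bar S(n)$
the least average depth of its leaves. Counting leaves gives
\[
S(n)\ \ge\ \bar S(n)\ \ge\ \lg n!\ =\ n\lg n-(1.4426\ldots)n+O(\log n).
\]
The question is how large the excess over $\lg n!$ has to be.

For a long time all known algorithms had a linear excess. The MergeInsertion sort of Ford
and Johnson~\cite{FJ59} needs at most about $n\lg n-1.32n$ comparisons in the worst case.
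For its average, Edelkamp and Wei\ss~\cite{EW14} proved the linear coefficient $-1.3999$,
and Stober and Wei\ss~\cite{SW19} improved it to $-1.4005$. Iwama and Teruyama~\cite{IT17}
reached $-1.4106$ by combining MergeInsertion with an insertion of two elements at a time.
Sergeev~\cite{Ser21} then proved that $S(n)=\lg n!+o(n)$, with the remainder
$O(n\log^{-1/5}n)$. To our knowledge this has been the best bound for both $S(n)$ and
$\bar S(n)$.

{\bf Our Contribution}~~ We prove that
\[
\bar S(n)\le \lg n!+O(n^{3/4}\log n)
\qquad\text{and}\qquad
S(n)\le \lg n!+O\!\left(\frac{n\log\log n}{\log n}\right).
\]
The first bound (Theorem~\ref{thm:avg}) is our main result, and the second is
Theorem~\ref{thm:worst}. We do not reach an excess of $O(\log n)$; see
Section~\ref{sec:final}.

Binary insertion wastes nothing when the number of candidate gaps is a power of two, but
for a typical number it wastes a constant fraction of a comparison. Suppose that a new
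element is known to lie in a certain interval of the sorted sequence, and that the sequence
doubles in length, growing evenly everywhere. At some moment the number of gaps in the
interval is a power of two. We call this moment the \emph{deadline} of the element, and we
want to insert every element at its deadline. These insertions are themselves the growth of
the sequence, so the plan works only if the deadlines are uniformly distributed over time in
every part of the sequence. Bisecting an interval does not move its deadline, but comparing
two new elements does. We use a bounded number of rounds of such comparisons to obtain the
uniform distribution, and a randomly shifted grid to obtain it everywhere.

{\bf Related Work}~~ Comparing elements in pairs and then ordering the insertions to meet
powers of two is the idea of MergeInsertion~\cite{FJ59,Knuth98}. Merging a pair into a
sorted sequence was studied in~\cite{HL71,TAB86}. Our basic operation locates one member of
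an ordered pair by tests that halve the probability; it comes from the procedure
{\sc 2Merge} of~\cite{IT17}. Processing new elements in groups, so that almost every one is
inserted into an interval of favorable length, is the principle of Sergeev's group
insertion~\cite{Ser21}. Shifting a grid is a standard device, see for instance~\cite{HM85}.
The new part of the average-case algorithm is the control of the distribution of deadlines.
The only outside result our proofs use is the Chernoff bound.

{\bf Notations and Assumptions.}
We write $\lg$ for $\log_2$ and $y^+$ for $\max(y,0)$. All implied constants are absolute.
For the average case we take the elements to be independent and uniform in $[0,1]$; the
algorithm can only compare them. It may make random choices, because some fixed outcome of
these choices gives a deterministic algorithm whose average is no larger.

Let $T$ be a sorted sequence of $m-1$ elements, which has $m$ \emph{gaps}. The
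\emph{position} of a new element $x$ is $z(x)=i/m$ if $x$ belongs to the $i$th gap.
Positions always refer to $T$, even after other elements have been inserted. For a real $t$,
the \emph{test} ``$z(x)\le t$'' is answered by one comparison with an element of $T$, and we
count one comparison even if the answer is already known. Intervals have the form $(a,b]$.
An interval $I$ contains $m|I|$ positions, up to an error of at most one.

\section{The Algorithm and Its Analysis}\label{sec:avg}

Our procedure, Algorithm~\ref{alg:main}, inserts $m$ new elements into $T$, where $m$ is
large. Let $D$ be the power of two with $D^4\le m<16D^4$, and put
\[
\delta=\frac{\lg m}{D},\qquad W=[49/50,\,1).
\]
Two absolute constants $R$ and $K$, where $K$ is a power of two, and two functions $b$ and
$u$ will be fixed below.

Each new element $x$ carries an interval $I_x$ known to contain $z(x)$, and a \emph{nominal
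length} $\lambda_x$, which is usually close to $|I_x|$. Its \emph{phase} $s_x$ and
\emph{deadline} $\rho_x$ are
\[
s_x=(-\lg(m\lambda_x))\bmod 1\ \in[0,1),\qquad \rho_x=m2^{s_x}\in[m,2m).
\]
Thus $j_x:=\lg(\rho_x\lambda_x)$ is an integer.

A \emph{pair operation} takes two elements with the same interval $J$ and begins by
comparing them. We call the larger one $A$ and the smaller one $B$. In describing the
operation we rescale $J$ to $(0,1]$ and write $A,B$ for the rescaled positions as well. For
$0\le\alpha<\beta$, the \emph{band} $(o;\alpha,\beta)$ is the region
\[
o+\alpha<A\le o+\beta,\qquad o<B\le A .
\]
It has \emph{width} $w=\beta-\alpha$, \emph{mean height} $h=(\alpha+\beta)/2$ and area $wh$.
After the first comparison the pair is in the band $(0;0,1)$, of area $1/2$. The points
$v_i=\sqrt{\alpha^2+(\beta^2-\alpha^2)i/k}$ divide a band into $k$ \emph{sub-bands}
$(o;v_{i-1},v_i)$ of equal area. If $k$ is a power of two, then $\lg k$ tests on $A$ find the
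sub-band that contains the pair. Algorithms~\ref{alg:slice} and~\ref{alg:sep} are our two
ways to continue.

The \emph{history} of an element records its shift and cell, its role ($A$ or $B$) and the
answers in each of its pair operations, and whether it stayed active. It does not record the
numbers $V$ drawn by {\sc Slice}. A \emph{class} is the set of active elements with a given
history; they all have the same interval. To \emph{pair up} a class is to match its members
in input order, discarding one of them if their number is odd.

\begin{algorithm}[t]
\caption{{\sc DeadlineInsertion}}\label{alg:main}
{\bf Input:} A sorted sequence $T$ of length $m-1$ and $m$ new elements.\\
{\bf Output:} Sorted sequence of length $2m-1$.\\
Round 0. Each new element $x$ draws a \emph{shift} $q$ uniformly from $\{0,\ldots,D-1\}$.
The points $k/D+q/D^2$, $1\le k<D$, divide $(0,1]$ into $D$ \emph{cells}. Find the cell $I_x$
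of $x$ by $\lg D$ tests and set $\lambda_x=1/D$. \emph{Discard} $x$ if its cell is the first
or the last. Otherwise $x$ is \emph{active}.\\
Rounds $1,\ldots,R$. Pair up each class whose phase is not in $W$, and apply {\sc Separate}
to each pair. Elements that reach {\sc Slice} become \emph{final}; separated elements stay
active.\\
Round $R+1$. Pair up every class and apply {\sc Slice} to each pair, on the band $(0;0,1)$.
Call $B$ \emph{eligible} if the index of the sub-band is $i>D/K$. An eligible $B$ with new
phase $s$ stays active with probability $u(s)/b(s)$. All other sliced elements become
final.\\
Round $R+2$. Pair up every class and apply {\sc Slice} to each pair, on the band $(0;0,1)$.
Both elements become final.\\
Insertion. Insert the final elements in order of increasing deadline, each $x$ by the search
of Lemma~\ref{lem:search} within $I_x$, with $j=j_x$. Then insert the discarded elements by
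ordinary binary insertion.
\end{algorithm}

\begin{algorithm}[t]
\caption{{\sc Slice}}\label{alg:slice}
{\bf Input:} A pair $A>B$ known to lie in the band $(o;\alpha,\beta)$.\\
Step 1. Divide the band into $D$ sub-bands and find the one, $(o;v_{i-1},v_i)$, that contains
the pair. Let $w_i$ be its width and $h_i$ its mean height.\\
Step 2. Set $I_A=(o+v_{i-1},o+v_i]$ and $I_B=(o,o+v_i]$.\\
Step 3. Draw $V\in(v_{i-1},v_i]$ with density $v/(w_ih_i)$. Multiply $\lambda_B$ by $V$ and
$\lambda_A$ by $w_ih_i/V$.
\end{algorithm}

\begin{algorithm}[t]
\caption{{\sc Separate}}\label{alg:sep}
{\bf Input:} A pair $A>B$ in the band $(0;0,1)$.\\
Step 1. Divide the band into $K$ sub-bands and find the one, $(0;\alpha,\beta)$, that contains
the pair. Let $w$ be its width and $h$ its mean height. Let $t^*\ge0$ be the largest integer
with $2^{-t^*}h\ge w/2$.\\
Step 2. For $t=1,\ldots,t^*$, test whether $B\le(1-2^{-t})h$. At the first positive answer,
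set $I_A=(\alpha,\beta]$ and $I_B=((1-2^{1-t})h,(1-2^{-t})h]$, multiply $\lambda_A$ by $w$
and $\lambda_B$ by $2^{-t}h$, and stop. The pair is then \emph{separated}.\\
Step 3. If there is no positive answer, let $o=(1-2^{-t^*})h$ and apply {\sc Slice} on the
band $(o;\alpha-o,\beta-o)$.
\end{algorithm}

We first record four properties of the construction.

(P1) The thresholds in Step~2 of {\sc Separate} are at most $h-w/2=\alpha$. It follows that
every comparison in a pair operation halves the area of the region in which the pair may lie.
The two nominal lengths are multiplied by factors whose product is the final area. Hence
Rounds $0,\ldots,R+2$ use $\sum_x\lg(1/\lambda_x)$ comparisons in all, where the sum is over
the $m$ new elements.

(P2) The band in Step~3 of {\sc Separate} has width $w$ and mean height $2^{-t^*}h<w$. Hence
every band $(o;\alpha,\beta)$ given to {\sc Slice} has $\alpha\le\beta/3$. For its $i$th
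sub-band put $g_i=v_i/h_i$. Then
\begin{equation}\label{eq:g}
0\le g_i-1=\frac{v_i^2-v_{i-1}^2}{(v_i+v_{i-1})^2}\le\frac1i,
\qquad w_i\ge\frac{\beta^2-\alpha^2}{2\beta D}.
\end{equation}

(P3) Relative to the cell, the intervals of active elements before Round $R+1$, and the bands
sliced up to that round, come from a finite set that depends only on $R$ and $K$. An eligible
$B$ has $v_{i-1}\ge K^{-1/2}$. So every active element has $|I_x|,\lambda_x=\Omega(1/D)$.
By~(\ref{eq:g}), all intervals that occur have length at least $c_0D^{-2}$, for a constant
$c_0>0$.

(P4) There are $D^2$ choices of a shift and a cell. Hence $O(D^3)$ classes are ever paired
up, and the intervals of final elements come from a fixed family of size $O(D^4)$.

\medskip
The \emph{ideal process} follows one active element after Round~0. In it, every comparison is
answered by a fair coin and a partner is always available. We write $\prob^\circ$ and
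$\expe^\circ$ for this process, which is the same in all cells up to translation. Let $b$ be
the density of the phase at the end of Round $R+1$, restricted to the event that the element
is an eligible $B$. Let $a$ be the density on the complementary event. Thus $\int(a+b)=1$,
and neither function depends on $u$. (We read $u/b$ as $0$ where $b=0$.)

\begin{lemma}\label{lem:uniform}
There are constants $R$ and $K$ such that, for every large $m$, some measurable $u$ with
$0\le u\le b$ makes the final deadline in the ideal process uniform on $[m,2m)$.
\end{lemma}

The proof is in Section~\ref{sec:uniform}. From now on we use these $R$, $K$ and $u$.

Given the values in $T$, the positions of the new elements are independent with a common law
$\mu$. Call $T$ \emph{regular} if $|\mu(I)-|I||\le\delta|I|$ for every interval
$I\subseteq(0,1]$ with $|I|\ge c_0D^{-2}$. This holds with probability $1-O(1/m)$
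(Appendix~\ref{app:regular}). For a final element $x$, let $N_x$ be the number of gaps that
the current sequence has within $I_x$ when $x$ is inserted. The next two lemmas are proved in
Sections~\ref{sec:count} and~\ref{sec:sums}.

\begin{lemma}\label{lem:count}
Fix a regular $T$. With probability $1-O(1/m)$, every final element satisfies
$N_x\le(1+O(\delta))\rho_x|I_x|$.
\end{lemma}

\begin{lemma}\label{lem:sums}
Fix a regular $T$. The expected number of discarded elements is $O(m/D)$, and
\[
\expe\sum_{x\ \mathrm{final}}\lg\rho_x\le\sum_{i=m}^{2m-1}\lg i+O(\delta m),
\qquad
\expe\sum_{x\ \mathrm{final}}\left(\frac{|I_x|}{\lambda_x}-1\right)^{+}=O(\delta m).
\]
\end{lemma}

We also need a search that tolerates a small overshoot; see Appendix~\ref{app:search} for the
proof.

\begin{lemma}\label{lem:search}
For every integer $j$ there is a randomized search among $N$ gaps that always uses at most
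$\ceil{\lg N}$ comparisons and, for each target gap, uses at most $j+4(N/2^j-1)^+$ in
expectation.
\end{lemma}

We can now add up the cost. By (P1), each element $x$ may be charged $\lg(1/\lambda_x)$ plus
the cost of its insertion. By (P3), a discarded element is charged $O(\log m)$. On the event
of Lemma~\ref{lem:count}, a final element is charged, in expectation over its search, at most
\[
\lg\frac1{\lambda_x}+j_x+4\left(\frac{N_x}{\rho_x\lambda_x}-1\right)^{+}
\ \le\ \lg\rho_x+O(\delta)+8\left(\frac{|I_x|}{\lambda_x}-1\right)^{+}.
\]
The procedure never uses more than $O(m\log m)$ comparisons. So the cases in which $T$ is not
regular or the event of Lemma~\ref{lem:count} fails contribute $O(\log m)$ to the average. By
Lemma~\ref{lem:sums},
\[
\bar S(2m-1)\le\bar S(m-1)+\lg\frac{(2m-1)!}{(m-1)!}+O(m^{3/4}\log m).
\]
One more binary insertion gives $\bar S(2m)\le\bar S(2m-1)+\lg(2m)+1$. Therefore the excess
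$\bar S(n)-\lg n!$ is at most the excess at $\floor{(n-1)/2}$ plus $O(n^{3/4}\log n)$. Summing
over the recursion gives our main result.

\begin{theorem}\label{thm:avg}
$\bar S(n)\le\lg n!+O(n^{3/4}\log n)$.
\end{theorem}

\subsection{Proof of Lemma~\ref{lem:uniform}}\label{sec:uniform}

We regard $[0,1)$ as a circle and write $*$ for convolution on it. Let
$\kappa=\frac23\ln2=0.462\ldots$, and define the probability densities
\[
\nu_A(s)=\kappa4^s,\qquad \nu_B(s)=\kappa4^{1-s},\qquad
\nu=\tfrac12(\nu_A+\nu_B),\qquad \omega(s)=2^s\ln2 .
\]
The deadline is uniform exactly when the phase has density $\omega$. Note that
$2\kappa\le\nu\le\frac52\kappa$ and that $\nu$ is $3\kappa$-Lipschitz on the circle.

In the ideal process, {\sc Slice} on the band $(0;0,1)$ draws $V$ with density $2v$ on
$(0,1]$, and $w_ih_i=1/(2D)$ is a power of two. So it adds $\lg V$ to the phase of $A$ and
$-\lg V$ to the phase of $B$. Modulo~1 these increments have densities $\nu_A$ and $\nu_B$,
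and they are independent of the past. On any other band that we slice, $V/\beta$ has density
at most $\frac98\cdot2v$ by (P2). So in all cases the increment has density at most $5\kappa$.

\emph{Choice of $R$ and $K$.} In the $i$th sub-band, {\sc Separate} reaches Step~3 with
probability $2^{-t^*}<w/h\le2/i$. Its overall probability of doing so is therefore at most
$2(1+\ln K)/K$. If the pair is separated, the phase of $B$ increases by $-\lg h$ modulo~1. As
$K\to\infty$, the law of $h$ converges to the density $2v$. Hence the law of $-\lg h\bmod1$
converges, uniformly over arcs, to the density $\nu_B\ge\kappa$. So for all large $K$, and
whatever its current phase, an element given to {\sc Separate} comes out separated and with
phase in $W$ with probability at least $\frac12\cdot\frac{\kappa}{50}-o(1)\ge\frac1{500}$.

Let $1-\xi$ be the probability that the element enters Round $R+1$ with phase in $W$. Then
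\[
\xi\le(1-1/500)^R+2R(1+\ln K)/K .
\]
We fix $R$, and then $K\ge128$, so that $\xi\le1/100$.

\emph{Bounds on $a$ and $b$.} Three kinds of elements contribute to $a$.
\begin{itemize}
\item Those that enter Round $R+1$ with phase in $W$ and take the role $A$ contribute at most
$\frac\kappa2\,4^{s+1/50}\le\frac\kappa2\,4^s+0.06\kappa$.
\item Those that enter with phase in $W$ and become ineligible $B$'s contribute at most
$2\kappa/K$. Indeed, their mass is at most $1/(2K)$, and given $V\le K^{-1/2}$ the variable
$V\sqrt K$ again has density $2v$.
\item All others contribute at most $5\kappa\xi$.
\end{itemize}
The elements that enter with phase in $W$ contribute at least $(1-\xi)(\nu-3\kappa/50)$ to
$a+b$. Altogether,
\[
a(s)\le\frac\kappa2\,4^s+\frac\kappa6,\qquad a(s)+b(s)\ge\nu(s)-\frac\kappa6 .
\]
Put $y=2^s\in[1,2)$, so that $\omega(s)=\frac32\kappa y$. We have
$\frac32y-\frac12y^2\ge1$ on $[1,2]$. The function
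$(\omega-\nu)/\kappa=\frac32y-\frac12y^2-2y^{-2}$ increases on $[1,2]$ to the value $\frac12$.
Hence
\begin{equation}\label{eq:room}
\omega-a-b\le\tfrac23\kappa,\qquad \omega-a\ge\tfrac56\kappa .
\end{equation}

\emph{Choice of $u$.} Round $R+2$ removes the density $u$ and returns the density $u*\nu$. So
we need
\begin{equation}\label{eq:balance}
a+b-u+u*\nu=\omega .
\end{equation}
Let $\mathcal C$ be the set of measurable $f$ with $\frac23\kappa\le f\le\frac56\kappa$ and
$\int f=\frac13$. It is complete in the supremum norm and contains the constant $\frac13$. For
$f\in\mathcal C$ put $u_f=a+b-\omega+f$. Then $\int u_f=\frac13$, and $0\le u_f\le b$
by~(\ref{eq:room}). Since $2\kappa\le\nu\le\frac52\kappa$, it follows that
$u_f*\nu\in\mathcal C$. For $f,f'\in\mathcal C$ the difference $f-f'$ has integral zero, so
\[
\|u_f*\nu-u_{f'}*\nu\|_\infty=\|(f-f')*(\nu-2\kappa)\|_\infty\le(1-2\kappa)\|f-f'\|_\infty .
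\]
Thus $f\mapsto u_f*\nu$ is a contraction of $\mathcal C$. If $f$ is its fixed point, then
$u=u_f$ satisfies~(\ref{eq:balance}). \qed

\subsection{Proof of Lemma~\ref{lem:count}}\label{sec:count}

We first compare the life of one element with the ideal process. Then we average over the
shifts, and finally we prove concentration.

\emph{One element.} Let $\mathcal F_r$ consist of all answers and random choices in Rounds
$0,\ldots,r$. Given $\mathcal F_r$, the active elements are independent, and the law of each
depends only on its class. This follows by induction on $r$. The outcome of a pair operation
concerns only that pair. A separated outcome just says that the two positions lie in two given
disjoint intervals. After Round $R+1$, at most one member of each pair is active.

For a class with interval $J$ and any set $E$, the law of the class satisfies
\begin{equation}\label{eq:class}
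\prob[z\in E]\le(1+O(\delta))\,\mu(E\cap J)/|J| .
\end{equation}
For the classes paired up to Round $R+1$, the law is $\mu$ conditioned on $J$,
so~(\ref{eq:class}) follows from regularity. In Round $R+2$ it is the law of $B$ given that
$z(A)\in I_A$, and $J=I_B$. Here the probability is at most
\[
\frac{\mu(E\cap J)\,\mu(I_A)}{\mu(J\setminus I_A)\,\mu(I_A)},
\]
and $|J\setminus I_A|/|J|=v_{i-1}/v_i\ge1-K/D$. This gives~(\ref{eq:class}) again.

The \emph{free process}, with law $\prob^*$, follows one element of the actual algorithm from
the start, except that its partner is always a fresh independent sample from the law of its
class. Let $\tau$ be a history of the ideal process at the end of which the element is final.
Let $I_\tau$ be its last interval, in coordinates in which the cell is $(0,1]$, and let
$g_\tau$ be the value $g_i$ of its last {\sc Slice}. For a cell $C$ of the shift $q$, other
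than the first and the last, let $I_\tau^C$ be the copy of $I_\tau$ in $C$. We claim that for
every set $E$, and every event $G$ determined by the element's numbers $V$,
\begin{equation}\label{eq:dom}
\prob^*[\,C,\ \tau,\ G,\ z\in E\mid q\,]
\le(1+O(\delta))\,g_\tau\,\prob^\circ[\tau,G]\,\frac{\mu(E\cap I^C_\tau)}{|I_\tau|}.
\end{equation}

The cell is $C$ with probability at most $(1+\delta)/D$. In a pair operation, the ideal
probability of a given role and given answers is the area of the resulting region.
By~(\ref{eq:class}) and regularity, the free probability of a separated outcome is at most
$1+O(\delta)$ times its area. The free probability of being an eligible $B$ in sub-band $i$ is
at most $(1+O(\delta))w_iv_i$. This is also at most $1+O(\delta)$ times the area $w_ih_i$,
since $g_i\le1+K/D$. Given the answers, the numbers $V$ and the decision to stay active have
the same law in both processes and are independent of the positions.

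It remains to consider the last pair operation, on an interval $J$. If the element is $A$, its
partner must lie in $(o,o+v_i]$. If it is $B$, its partner must lie in $(o+v_{i-1},o+v_i]$. So
the probability of this outcome together with $z\in E$ is at most $1+O(\delta)$ times
\[
v_i\,\frac{\mu(E\cap I^C_\tau)}{|J|}\qquad\text{or}\qquad
w_i\,\frac{\mu(E\cap I^C_\tau)}{|J|},
\]
respectively. In both cases this equals $w_ih_i\,g_\tau\,\mu(E\cap I_\tau^C)/|I_\tau^C|$. There
are at most $R+2$ operations and $|I^C_\tau|=|I_\tau|/D$, so multiplying the bounds
proves~(\ref{eq:dom}).

An element is sliced at most twice, and in the ideal process the index $i$ is uniform each
time. So~(\ref{eq:g}) gives
\begin{equation}\label{eq:meang}
\expe^\circ[g_\tau-1]\le\frac2D\sum_{i=1}^D\frac1i=O(\delta).
\end{equation}

\emph{Averaging over the shifts.} Fix $\rho\in[m,2m]$ and define, for $y\in(0,1]$,
\[
H(y)=\sum_\tau g_\tau\,\prob^\circ[\tau,\ \rho_x\le\rho]\,
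\frac{\mathbf 1[y\in I_\tau]}{|I_\tau|}.
\]
By Lemma~\ref{lem:uniform} and~(\ref{eq:meang}), $\int H\le(\rho-m)/m+O(\delta)$.

We show that $H$ has total variation $O(\log D)$. Group its terms by the class in which the
last operation takes place and by the band that is sliced. Let $p$ be the ideal probability of
the class. Its interval $J$ has length $\Omega(1)$ relative to the cell. Up to the factor
$p/|J|$, and in the coordinates of $J$, the terms of the group add up to
\[
\sum_{i=1}^D v_i\pi_i\,\mathbf 1_{(o+v_{i-1},\,o+v_i]}
+\sum_{i=1}^D w_i\pi'_i\,\mathbf 1_{(o,\,o+v_i]} .
\]
Here $\pi_i$ and $\pi_i'$ are the conditional probabilities of becoming final with deadline at
most $\rho$, given sub-band $i$ and the role $A$ or $B$, respectively.

The second sum is at most $1$ and is monotone on its support, so its variation is at most $2$.
For the first sum, fix the nominal length before the operation. The set of $V$ that give $A$ a
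deadline at most $\rho$ has at most two boundary points in each range $(2^{-k-1},2^{-k}]$.
Since $v_1\ge\beta/\sqrt D$, only $O(\log D)$ of the ranges $[v_{i-1},v_i]$ contain a boundary
point. Along a run of other indices, $\pi_i$ is constant. Hence
$\sum_i|\pi_{i+1}-\pi_i|=O(\log D)$, and averaging over the nominal length preserves this
bound. As $v_i$ is increasing and at most $1$, the first sum has variation $O(\log D)$.
Finally, the numbers $p$ add up to $O(1)$ over all groups, since there are $R+2$ rounds and at
most $K+1$ bands for each class. This proves the bound on the variation.

Under the shift $q$, a point $y$ outside the first and last cells has the coordinate
$Dy-q/D$ modulo~$1$ in its cell. As $q$ varies, these values are $D$ equally spaced points. The
average of $H$ over them is at most $\int H+O(\log D)/D$. Summing~(\ref{eq:dom}) over $q$, $C$
and $\tau$, and using regularity, we obtain for every interval $I$ with $|I|\ge c_0D^{-2}$
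\begin{equation}\label{eq:mean}
m\,\prob^*[\,x\text{ is final},\ z(x)\in I,\ \rho_x\le\rho\,]
\le(\rho-m)|I|+O(\delta m|I|).
\end{equation}

\emph{Concentration.} Fix $I$ and $\rho$, and say that an element \emph{scores} if the event
in~(\ref{eq:mean}) holds for it. In the actual algorithm, let $X_r$ be the number of scoring
elements that become final in Round $r$. Let $Y_r$ be the sum, over the elements active after
Round $r$, of their probability of scoring in the free process given their history and nominal
length. Let $Y_{-1}$ be the left side of~(\ref{eq:mean}), and let $\mathcal F_{-1}$ be trivial.

Given $\mathcal F_{r-1}$, the variable $X_r+Y_r$ is a sum of independent terms in $[0,2]$, one
for each pair and one for each active element that is not paired. Each member of a pair makes
one step of the free process, and discarding only removes nonnegative terms. So the
conditional mean of $X_r+Y_r$ is at most $Y_{r-1}$. If $Y_{r-1}\le2m|I|$, the Chernoff bound
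gives
\[
X_r+Y_r\le Y_{r-1}+\delta m|I|
\]
except with probability $\exp(-\Omega(\delta^2m|I|))=\exp(-\Omega(\log^2m))$, because
$m|I|\ge c_0D^2$. By~(\ref{eq:mean}) and induction, the condition $Y_{r-1}\le2m|I|$ holds in
all $R+3$ rounds unless one of these exceptions occurs. Adding the inequalities shows that at
most $(\rho-m)|I|+O(\delta m|I|)$ elements score.

Take a union bound over the $O(D^4)$ intervals of (P4) and the integers $\rho\in[m,2m]$. For a
final $x$, the number $N_x$ is the number of gaps of $T$ in $I_x$ plus the number of elements
inserted there before $x$. The latter all score for $I=I_x$ and $\rho=\ceil{\rho_x}$. Hence
\[
N_x\le m|I_x|+1+(\rho_x+1-m)|I_x|+O(\delta m|I_x|)\le(1+O(\delta))\rho_x|I_x| .
\]
\qed

\subsection{Proof of Lemma~\ref{lem:sums}}\label{sec:sums}

For each shift, the first and last cells have total length $2/D$, so Round~0 discards $O(m/D)$
elements in expectation. By (P4), the later rounds discard $O(D^3)=O(m/D)$ elements.

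Let $F\ge0$ be a function of the history within the cell and the numbers $V$ of a final
element. The comparison of conditional means at the end of Section~\ref{sec:count} applies with
$F$ in place of the indicator of scoring. It shows that the expected sum of $F$ over the final
elements is at most $m$ times its mean in the free process, where we put $F=0$ for a discarded
element. Taking $E=(0,1]$ in~(\ref{eq:dom}) and summing over the cells, we get
\begin{equation}\label{eq:F}
\expe\sum_{x\ \mathrm{final}}F(x)\le(1+O(\delta))\,m\,\expe^\circ[g_\tau F].
\end{equation}
For $F=\lg(\rho_x/m)\in[0,1)$, Lemma~\ref{lem:uniform} and~(\ref{eq:meang}) now give
\[
\expe\sum_{x\ \mathrm{final}}\lg\rho_x\le\int_m^{2m}\lg t\,dt+O(\delta m)
\le\sum_{i=m}^{2m-1}\lg i+O(\delta m).
\]

Next consider the ratio $|I_x|/\lambda_x$. It equals $1$ until $x$ is sliced. For $A$,
{\sc Slice} multiplies it by $V/h_i\le g_i$. For $B$, it multiplies it by $v_i/V$, which is at
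least $1$ and has mean $g_i$ given $i$. If $x$ is sliced twice, the first factor is at most
$v_i/v_{i-1}=1+O(1/D)$. As in~(\ref{eq:meang}), it follows that
$\expe^\circ(|I_x|/\lambda_x-1)^+=O(\delta)$. Since $g_\tau\le2$, inequality~(\ref{eq:F})
completes the proof. \qed

\section{Improvement in the Worst Case}\label{sec:worst}

In the worst case we cannot rely on even growth of the sequence. Instead we insert so few
elements at a time that their intervals hardly grow, and we slice repeatedly until an interval
is slightly shorter than a power of two. We widen the slices that achieve this and narrow all
the others, so that an input which avoids the former saves us a little in every round.

In this section we multiply positions by $m$, so an interval of length $\ell$ contains at most
$\ell+1$ gaps of $T$. For $0<\eta\le2$, call $\ell$ \emph{$\eta$-good} if
$2^{j-\eta/2}\le\ell\le2^{j-\eta/4}$ for some integer $j$. Define
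\[
P_\eta(\ell)=\begin{cases}\lg\ell+\eta/2&\text{if $\ell$ is $\eta$-good,}\\
\lg\ell+\eta&\text{otherwise.}\end{cases}
\]

\begin{lemma}\label{lem:worst}
Let $c=2^{-11}$, $0<\eta\le2$ and $\ell>0$, and let $Q\ge(c\eta^2)^{-2}$ be an integer. There
are points $0=v_0<v_1<\cdots<v_Q=\ell$ such that, for every $i$, the width $w_i=v_i-v_{i-1}$ is
at least $\ell/(8Q)$ and
\[
\lg(2Q)+P_\eta(w_i)+P_\eta(v_i)\le2(\lg\ell+\eta-c\eta^2).
\]
\end{lemma}

\begin{proof}
Scaling by a power of two, we may assume that $1\le\ell<2$. Let
$Z=[2^{-\eta/2},2^{-3\eta/8}]\subseteq[\frac12,1]$ and $\Delta=c\eta^2\ell$. Both $|Z|$ and
$2^{-\eta/4}-2^{-3\eta/8}$ are at least $\eta/24$, and $\eta/24\ge\Delta$. On $[0,\ell]$ define
$f(v)=2(v+\Delta)2^{-\eta/2}$ for $v\in Z$, and $f(v)=2(v+\Delta)$ elsewhere. Let $M=\int f$.
Since $f\ge v+\Delta$ and $1-2^{-\eta/2}\ge\eta/4$,
\[
\ell^2/2\le M\le\ell^2+2\Delta\ell-\eta^2/96\le\ell^2(1-2c\eta^2).
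\]
Choose the $v_i$ so that $f$ has integral $M/Q$ on each $(v_{i-1},v_i]$. From
$\Delta\le f\le4\ell$ we get $\ell/(8Q)\le w_i\le\ell^2/(Q\Delta)\le\Delta$. In particular,
$v+\Delta\ge v_i$ throughout $(v_{i-1},v_i]$.

If this interval misses $Z$, then $2w_iv_i\le M/Q$. If it meets $Z$, then $v_i$ is $\eta$-good
and $2w_iv_i2^{-\eta/2}\le M/Q$. In both cases the left side of the claimed inequality is at
most $\lg M+2\eta$, and $\lg M\le2\lg\ell-2c\eta^2$.
\end{proof}

Put $\eta_r=2/(1+2cr)$, so that $\eta_0=2$ and $\eta_{r+1}\ge\eta_r-c\eta_r^2$. For an integer
$L$, let $Q$ be the least power of two with $Q\ge(c\eta_L^2)^{-2}$; thus $Q=O(L^4)$. For large
$m$, take the largest $L$ with $(8Q)^L\le m^{1/4}$. Then $L=\Theta(\log m/\log\log m)$.

We insert $k=\floor{\sqrt m}$ new elements into $T$. At first they are all active, with the
interval $(0,m]$. For $r=L-1,L-2,\ldots,0$ we perform the following round.
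\begin{enumerate}
\item Match the active elements that have the same interval. If one is left over, retire it.
\item For each pair with interval $(o,o+\ell]$, take the points $v_i$ of Lemma~\ref{lem:worst}
for $\eta=\eta_r$. Compare the two elements and locate the larger one in some
$(o+v_{i-1},o+v_i]$. Give the smaller one the interval $(o,o+v_i]$. This takes $\lg(2Q)$
comparisons.
\item Retire the elements whose new length is $\eta_r$-good.
\end{enumerate}
Finally we insert all $k$ elements one by one, each by binary search within its interval.

Every interval has length $\ell\ge m(8Q)^{-L}\ge m^{3/4}$, and its search costs at most
$\ceil{\lg(\ell+k+1)}\le\lg\ell+2$. If $\ell$ is $\eta_r$-good with exponent $j$, then
$\ell+k+1\le2^j$, because $(k+1)/\ell=O(m^{-1/4})$ is less than $2^{\eta_L/4}-1$ for large $m$.
In that case the search costs at most $j\le P_{\eta_r}(\ell)$.

Give each element the credit $\lg m+\eta_L$ at the start. Suppose that, before round $r$, every
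active element holds at least $\lg\ell+\eta_{r+1}$, where $\ell$ is the length of its interval.
By Lemma~\ref{lem:worst}, a pair can pay for its comparisons and still leave each member
$P_{\eta_r}$ of its new length. This pays for the search of a member that retires, and it
maintains the invariant for one that does not. An element still active at the end holds
$\lg\ell+2$, which pays for its search. A left-over element lacks at most $2$. Each round
multiplies the number of different intervals by at most $2Q$, so there are at most
$(2Q)^L\le m^{1/4}$ left-over elements in all. The total cost is thus at most
\[
k(\lg m+\eta_L)+2m^{1/4}\le\sum_{i=m}^{m+k-1}\left(\lg i+
O\!\left(\frac{\log\log m}{\log m}\right)\right).
\]
To sort $n$ elements, we sort the first $\ceil{\sqrt n}$ by binary insertion, add batches as
above while a full batch remains, and insert the last $O(\sqrt n)$ elements by binary
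insertion. Each binary insertion among $i$ gaps costs less than $\lg i+1$. This proves the
following.

\begin{theorem}\label{thm:worst}
$S(n)\le\lg n!+O(n\log\log n/\log n)$.
\end{theorem}

\section{Final Remarks}\label{sec:final}

The statement one would most like is $\bar S(n)=\lg n!+O(\log n)$, which would give the average
complexity to the accuracy with which the lower bound is usually quoted. We have neither proved
nor disproved it, and we do not claim that the exponent $3/4$ is optimal. With $D_1$ cells and
$D_2$ sub-bands, our analysis loses about $m/D_1$ in the two outer cells, about $m/D_2$ in
slicing, and about $\sqrt{mD_1D_2}$ through random fluctuations of the numbers $N_x$. These
terms balance at $m^{3/4}$, so a smaller exponent needs a better treatment of at least one of
them. It also remains open whether a power saving is possible in the worst case. The constants
in both theorems are far too large for practical use.

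\appendix
\section*{Appendix}

\section{Regularity of $T$}\label{app:regular}

An interval $I$ with $|I|\ge c_0D^{-2}$ contains $k=\Omega(D^2)$ positions, where
$|k-m|I||\le1$. Its measure $\mu(I)$ is the sum of $k$ consecutive spacings of $m-1$
independent uniform points. If $k=m$, this sum is $1$. Otherwise it has the law of the $k$th
smallest of the points. Apply the Chernoff bound to the numbers of points below
$(1-\delta/2)k/m$ and below $(1+\delta/2)k/m$. It shows that
$|\mu(I)-k/m|\le\frac\delta2\,k/m$, except with probability
$\exp(-\Omega(\delta^2k))=\exp(-\Omega(\log^2m))$. There are at most $m^2$ sets of consecutive
positions, and $1/k=o(\delta)$. So $T$ is regular with probability $1-O(1/m)$. \qed

\section{Proof of Lemma~\ref{lem:search}}\label{app:search}

If $N\le2^j$, ordinary binary search costs at most $j$. If $t=N/2^j-1\ge1$, it costs at most
$j+1+\lg(1+t)\le j+2t$. In the remaining case, $N=2^j+r$ with $0<r<2^j$. Mark
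$\floor{N/(2r)}\ge N/(4r)$ disjoint blocks of $2r$ consecutive gaps, choose one block uniformly
at random, and group its gaps into $r$ adjacent pairs. This leaves $2^j$ groups, so $j$
comparisons find the group of the target. One more comparison is needed only if the target lies
in the chosen block, which has probability at most $4r/N\le4(N/2^j-1)$. \qed

\end{document}
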